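\documentclass{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Hyp}[equation]{Hypotheses}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Der}{D}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}
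\newcommand{\cat}[1]{\mathscr{#1}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\gm}{\mathfrak{m}}

\begin{document}

\title{Which frames are frames of smashing tensor-ideals?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all countably based frames that occur as the frame of smashing tensor-ideals of a rigidly-compactly generated tensor-triangulated category. Without any countability assumption, we prove that countable meets of smashing ideals distribute over directed joins, and that every stably compact space is a smashing spectrum.
\end{abstract}

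\maketitle
\tableofcontents

\section{Introduction}

Let us call \emph{smashing frame} any lattice isomorphic to the lattice $\Sm(\cat T)$ of smashing $\otimes$-ideals of a rigidly-compactly generated tensor-triangulated category~$\cat T$. Our main result, proved in Section~\ref{se:class}, is the following classification.

\begin{Thm}
\label{thm:main}
A frame with a countable basis is a smashing frame if and only if it is the frame of open subsets of a locally compact sober space in which the set of limits of every ultrafilter is non-empty and connected.
\end{Thm}

Here is some context. Balmer, Krause and Stevenson \cite[Thm.\,5.5]{BKS} proved that $\Sm(\cat T)$ is a frame, as a step towards a `big spectrum' of~$\cat T$. Balchin and Stevenson~\cite{BS} studied its space of points, the \emph{smashing spectrum}, and asked whether $\Sm(\cat T)$ is always spatial. Criteria for this were sought in~\cite{GMSVZ}, and Liang and Zou~\cite{LZ} showed that $\Sm(\cat T)$ is $\omega_1$-coherent. Barthel and Heard~\cite{BH} then answered the question in the negative, with derived categories of commutative rings. These rings can even be countable.

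So smashing frames can be worse than topologies, and one wants to know what they can be. For Zariski spectra, the answer to the corresponding question is Hochster's theorem~\cite{Hochster}. If compact generation is dropped, every frame occurs, by a theorem of Aoki~\cite{Aoki} on categories of sheaves. In the rigidly-compactly generated setting there are computations, for instance for valuation domains~\cite{BT}, but we know of no earlier classification.

The condition in Theorem~\ref{thm:main} sits between two familiar ones. A space is compact when the limit sets of ultrafilters are non-empty. A locally compact sober space is \emph{stably compact} when these sets are irreducible; spectral spaces and compact Hausdorff spaces are the basic examples.

\medbreak

The theorem asserts in particular that a countably based smashing frame is spatial. This comes from a distributive law which supplements the one of~\cite{BKS} and holds for every~$\cat T$. Its meets are those of the lattice, which need not be intersections.

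\begin{Thm}
\label{thm:law-intro}
Let $\{\cat S_{n,i}\}_{i\in I_n}$ be a directed family in $\Sm(\cat T)$, for each $n\in\bbN$. Then
\begin{equation}
\label{eq:law}
\bigwedge_{n\in\bbN}\ \bigvee_{i\in I_n}\cat S_{n,i}\ =\ \bigvee_{\varphi\in\prod_n I_n}\ \bigwedge_{n\in\bbN}\cat S_{n,\varphi(n)}\,.
\end{equation}
This is optimal: the analogous law for $\aleph_1$ directed families fails for some~$\cat T$.
\end{Thm}

The construction of categories is the larger part of the work. It also applies to spaces of arbitrary size.

\begin{Thm}
\label{thm:real-intro}
Let $X$ be a stably compact space, or the coequalizer of two continuous maps between compact Hausdorff spaces. Then the frame $\calO(X)$ of open subsets of~$X$ is isomorphic to $\Sm(\cat T)$ for some~$\cat T$. If $X$ is non-empty and connected, one can arrange that the Balmer spectrum $\Spc(\cat T^c)$ is a single point.
\end{Thm}

For instance, the unit interval is the smashing spectrum of a category whose compact objects have no non-trivial thick $\otimes$-ideal.

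\medbreak

The proof of Theorem~\ref{thm:main} goes around a circle. Section~\ref{se:nec} derives the topological conditions from~$\cat T$. Section~\ref{se:graphs} shows that a space satisfying them has the same open sets as the coequalizer of two maps between profinite sets. Section~\ref{se:glue} glues tensor categories along such a `profinite graph'. The gluing needs a category with only two smashing ideals, containing a morphism which can be specialized both to zero and to a split epimorphism. Appendix~\ref{app:path} builds one from Deligne's category $\Rep(\GL_\delta)$. The idea of using this category with a universal marked morphism is due to Barthel, Hyslop and Ramzi~\cite{BHR}. Other debts are listed in Remark~\ref{rem:credits}, and what remains open is stated in Remark~\ref{rem:open}.

\section{Reminders on frames and on ideals of morphisms}
\label{se:review}

\begin{Rem}
\label{rem:frames}
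A \emph{basis} of a frame is a subset of which every element of the frame is a join. Directed families are non-empty. We write $u\ll a$ if every directed family with join $\ge a$ has a member $\ge u$. A frame is \emph{continuous} if every $a$ is the join of the $u\ll a$.

Compact spaces are not assumed Hausdorff, and \emph{locally compact} means that every point has a basis of compact neighborhoods. By Hofmann--Lawson~\cite{HL}, the continuous frames are exactly the $\calO(X)$ with $X$ locally compact and sober. In such a space, $u\ll a$ if and only if $u\subseteq K\subseteq a$ for some compact~$K$. For points, we write $x\le x'$ if every open set containing $x$ contains~$x'$.
\end{Rem}

\begin{Def}
A space \emph{has connected limits} if the set of limits of every ultrafilter on it is non-empty and connected.
\end{Def}

\begin{Rem}
\label{rem:smash}
Throughout, $\cat T$ is rigidly-compactly generated and $\cat T^c$ is its subcategory of compact objects. By~\cite[\S\,3]{BF}, smashing $\otimes$-ideals $\cat S$ correspond to \emph{idempotent triangles}
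\[
\be_{\cat S}\to\unit\to\bff_{\cat S}\to\Sigma\be_{\cat S}\,,\qquad \be_{\cat S}\otimes\bff_{\cat S}=0\,,
\]
via $\cat S=\Ker(\bff_{\cat S}\otimes-)=\be_{\cat S}\otimes\cat T$. Thus $\cat S\subseteq\cat S'$ if and only if $\be_{\cat S}\otimes\bff_{\cat S'}=0$. Finite meets are intersections, and the join of a family is the localizing subcategory that it generates~\cite[Rem.\,5.12]{BKS}. If $\cat S=\bigvee_i\cat S_i$ is a directed join, then \cite[Thm.\,1.3 and Prop.\,5.2]{BKS} give
\begin{equation}
\label{eq:colim}
\Hom(x,\bff_{\cat S}\otimes y)=\colim_i\Hom(x,\bff_{\cat S_i}\otimes y)\qquad\textrm{for all }x,y\in\cat T^c.
\end{equation}
\end{Rem}

\begin{Rem}
\label{rem:J}
A \emph{$\otimes$-ideal of morphisms} is an additive two-sided ideal $\calJ$ of $\cat T^c$ which is stable under tensoring with objects of~$\cat T^c$. The composites of two morphisms in~$\calJ$ form another one, $\calJ^2$. For $\cat S\in\Sm(\cat T)$, let $\calJ_{\cat S}$ consist of the morphisms $g$ of $\cat T^c$ with $\bff_{\cat S}\otimes g=0$. Equivalently, $g$ factors through an object of~$\cat S$. We use three facts.
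\begin{enumerate}[\rm(a)]
\item We have $\calJ_{\cat S}=\calJ_{\cat S}^2$, by \cite[Thm.\,3.10]{BKS}.
\item If $\calJ_{\cat S}\subseteq\calJ_{\cat S'}$ then $\cat S\subseteq\cat S'$. Indeed, $\cat S$ is generated by the homotopy colimits of sequences in~$\calJ_{\cat S}$, by \cite[Lem.\,4.6]{BKS}.
\item If $\cat S=\bigvee_i\cat S_i$ is directed then $\calJ_{\cat S}=\bigcup_i\calJ_{\cat S_i}$. This follows from~\eqref{eq:colim}, since $g:x\to y$ is in $\calJ_{\cat S}$ if and only if the composite $x\to y\to\bff_{\cat S}\otimes y$ is zero.
\end{enumerate}
\end{Rem}

The next lemma is the tensor version of a result of Krause~\cite{Krause}.

\begin{Lem}
\label{lem:krause}
Let $\calJ=\calJ^2$ be a $\otimes$-ideal of morphisms. Then there is a smallest smashing $\otimes$-ideal $\cat S$ such that $\calJ\subseteq\calJ_{\cat S}$.
\end{Lem}

\begin{proof}
Let $\cat G$ be the essentially small class of homotopy colimits of sequences in~$\calJ$. It is stable under tensoring with compacts, so $\cat S=\Loc(\cat G)$ is a $\otimes$-ideal generated by a set. Given $g\in\calJ$, write $g=h_1g_1$, $h_1=h_2g_2$, and so on, with all factors in~$\calJ$. This shows that $g$ factors through an object of~$\cat G$. Hence an object $Y\in\cat S^\perp$ satisfies $\Hom(g,Y)=0$ for all $g\in\calJ$. The converse holds by the Milnor sequence. So $\cat S^\perp$ is closed under coproducts, $\cat S$ is smashing, and $\calJ\subseteq\calJ_{\cat S}$. Finally, if $\calJ\subseteq\calJ_{\cat S'}$ then $\bff_{\cat S'}\otimes\cat G=0$, hence $\cat S\subseteq\cat S'$.
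\end{proof}

\section{From smashing frames to spaces}
\label{se:nec}

\begin{Thm}
\label{thm:law}
The law~\eqref{eq:law} holds in $\Sm(\cat T)$.
\end{Thm}

\begin{proof}
Let $\cat S^0$ be the left-hand side of~\eqref{eq:law}. It clearly contains the right-hand side. For the converse, let $g_0\in\calJ_{\cat S^0}$. By Remark~\ref{rem:J}\,(b), it suffices to find $\varphi$ and a smashing $\otimes$-ideal $\cat S$, contained in every $\cat S_{n,\varphi(n)}$, such that $g_0\in\calJ_{\cat S}$.

Suppose that we have constructed $\cat S^n\subseteq\cat S^0$ and $g_n\in\calJ_{\cat S^n}$. Since $\Sm(\cat T)$ is a frame, $\cat S^n$ is the directed join of the $\cat S^n\wedge\cat S_{n,i}$ for $i\in I_n$. By Remark~\ref{rem:J}\,(c) there is an index $\varphi(n)$ such that
\[
g_n\in\calJ_{\cat S^{n+1}}\qquad\textrm{where}\qquad\cat S^{n+1}:=\cat S^n\wedge\cat S_{n,\varphi(n)}\,.
\]
Write $g_n=hh'$ with $h,h'\in\calJ_{\cat S^{n+1}}$ and put $g_{n+1}=h\oplus h'$.

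Let $\calJ$ be the $\otimes$-ideal of morphisms generated by all the~$g_n$. Each $g_n$ lies in $\calJ^2$, so $\calJ=\calJ^2$. Moreover $\calJ\subseteq\calJ_{\cat S^m}$ for every~$m$. Indeed, $g_n\in\calJ_{\cat S^n}\subseteq\calJ_{\cat S^m}$ for $n\ge m$, and $g_n$ belongs to the ideal generated by $g_m$ for $n<m$. Lemma~\ref{lem:krause} now provides~$\cat S$.
\end{proof}

\begin{Cor}
\label{cor:cont}
Let $\cat S\in\Sm(\cat T)$ and let $L$ be the frame of smashing $\otimes$-ideals contained in~$\cat S$. If $L$ has a countable basis then $L$ is continuous.
\end{Cor}

\begin{proof}
The frame $L$ inherits~\eqref{eq:law}. Fix $a\in L$ and let $N$ be the countable set of basis elements $b$ with $b\not\ll a$. We may assume that $N$ is not empty. For $b\in N$, choose a directed family $\{a_{b,i}\}_i$ with join $\ge a$ and no member $\ge b$. After intersecting with $a$, its join is~$a$. By~\eqref{eq:law}, $a$ is the join of the elements $c_\varphi=\bigwedge_{b\in N}a_{b,\varphi(b)}$. No element of $N$ lies below~$c_\varphi$. So each $c_\varphi$ is a join of elements $\ll a$, and hence so is~$a$.
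\end{proof}

The second constraint comes from lifting idempotents in a filtered colimit of rings.

\begin{Prop}
\label{prop:conn}
If $\Sm(\cat T)\cong\calO(X)$ for a space $X$, then $X$ has connected limits.
\end{Prop}

\begin{proof}
For $Z\subseteq X$ closed, let $\bff_Z$ be the right-idempotent of the smashing ideal corresponding to $X\smallsetminus Z$. Then $\bff_{Z}\otimes\bff_{Z'}\simeq\bff_{Z\cap Z'}$. Let $R_Z=\End(\bff_Z)\cong\Hom(\unit,\bff_Z)$. This is the commutative endomorphism ring of the unit of $\bff_Z\otimes\cat T$, and it vanishes only for $Z=\varnothing$.

A decomposition $Z=Z'\sqcup Z''$ into closed sets gives $\bff_Z\simeq\bff_{Z'}\oplus\bff_{Z''}$ by Mayer--Vietoris~\cite[Thm.\,3.13]{BF}, hence an idempotent of~$R_Z$. Conversely, an idempotent of $R_Z$ splits $\bff_Z$ into two right-idempotents whose tensor product is zero, hence gives such a decomposition.

Let $\calU$ be an ultrafilter on~$X$. Its set of limits $Z$ is the filtered intersection of the closed sets $D\in\calU$. By~\eqref{eq:colim} we have $R_Z=\colim_DR_D$, the maps $R_D\to R_Z$ being given by $\bff_Z\otimes-$. So $R_Z\neq0$ and $Z$ is not empty. Suppose that $Z=Z'\sqcup Z''$. The corresponding idempotent lifts to an idempotent of some~$R_D$. This gives $D=D'\sqcup D''$ with $D'\cap Z=Z'$ and $D''\cap Z=Z''$. One of the closed sets $D'$, $D''$ belongs to $\calU$ and therefore contains~$Z$. Hence $Z'$ or $Z''$ is empty.
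\end{proof}

\section{From spaces to profinite graphs}
\label{se:graphs}

This section is pure topology.

\begin{Def}
A \emph{graph} $H$ is a pair of continuous maps $s,t:E(H)\to V(H)$ from a space of edges to a space of vertices. It is \emph{profinite} if both spaces are. An open set $W\subseteq V(H)$ is \emph{invariant} if $s^{-1}W=t^{-1}W$. The invariant open sets form a frame $\calO(H)$, which does not depend on the orientation of the edges.

A graph \emph{over} $X$ is a graph with a continuous map $q:V(H)\to X$ such that $qs=qt$. We then write $q(e)=q(se)$ for an edge~$e$. The graph \emph{presents} $X$ if $q^{-1}:\calO(X)\to\calO(H)$ is bijective.
\end{Def}

\begin{Thm}
\label{thm:present}
Every second countable, locally compact, sober space with connected limits is presented by a profinite graph.
\end{Thm}

We shall first find a non-compact presentation and then compactify it. We need two elementary constructions.

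\begin{Rem}[Arrows]
\label{rem:arrow}
Let $C$ be profinite and let $\alpha,\beta:C\to V(H)$ be continuous. Let $\bar\bbN=\bbN\cup\{\infty\}$ be the one-point compactification, with $\infty+1=\infty$. To \emph{attach an arrow from $\alpha$ to $\beta$} is to add the vertices $C\times\bar\bbN$ and the edges $(C\times\bar\bbN)\sqcup C\sqcup C$. These edges join $(c,n)$ to $(c,n+1)$, join $(c,0)$ to $\beta(c)$, and join $(c,\infty)$ to $\alpha(c)$.

An invariant open set $W$ of $H$ has only one possible invariant extension, whose new part is
\[
(\beta^{-1}W\times\bbN)\ \cup\ (\alpha^{-1}W\times\{\infty\})\,.
\]
This is open if and only if $\alpha^{-1}W\subseteq\beta^{-1}W$. So restriction identifies the invariant open sets of the new graph with those $W\in\calO(H)$ which satisfy this inclusion. If $H$ is over $X$ and $q\alpha\le q\beta$ pointwise, the new graph is over $X$, with $q(c,n)=q\beta(c)$ for $n\in\bbN$ and $q(c,\infty)=q\alpha(c)$.
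\end{Rem}

\begin{Rem}[Accumulation]
\label{rem:accum}
Let $K=\lim_nV_n$ be a sequential limit of finite sets. For each $n$, let $P_n$ be a profinite set with a locally constant map $P_n\to V_n$, called the \emph{position}. We topologize $K\cup\coprod_nP_n$ as
\[
\lim_m\Big(V_m\sqcup\coprod_{n<m}P_n\Big).
\]
This is profinite, and metrizable if all $P_n$ are. Each $P_n$ is clopen. A point $y=(y_m)_m$ of $K$ has a basis of neighborhoods $N_m(y)$, consisting of the points of $K$ and of the $P_n$ with $n\ge m$ that lie over~$y_m$.
\end{Rem}

\begin{Hyp}
For the rest of the section, $X$ is non-empty, second countable, locally compact and sober. Fix a basis $U_0,U_1,\ldots$ closed under finite unions, and a sequence $(O_n,O'_n)_{n\ge1}$ in which every pair of basic open sets occurs infinitely often. For open sets $u$ and $a$, write $u\prec_na$ if $u\ll a$ and if
\[
a\subseteq O_n\cup O'_n\quad\Longrightarrow\quad u\subseteq O_n\ \textrm{ or }\ u\subseteq O'_n\,.
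\]
Every open set $a$ is the union of the $u\prec_na$. The relation $u\prec_na$ persists if we shrink $u$ or enlarge~$a$.
\end{Hyp}

\begin{Lem}
\label{lem:tower}
Let $V_0\xleftarrow{\pi}V_1\xleftarrow{\pi}\cdots$ be finite sets whose elements $v$ are labelled by non-empty open sets $b(v)\subseteq X$. Suppose that $b(v)\prec_nb(\pi v)$ for all $v\in V_n$, $n\ge1$. Then there is a continuous map $q:\lim_nV_n\to X$ such that the $b(y_n)$ form a basis of neighborhoods of $q(y)$, for every~$y$.
\end{Lem}

\begin{proof}
Fix $y$ and consider the filter of open sets containing some $b(y_n)$. It does not contain~$\varnothing$. If it contains the union of two basic open sets then it contains one of them, because that pair occurs as $(O_n,O'_n)$ for arbitrarily large~$n$. By induction, the same holds for finite unions of basic open sets. Since $b(y_{n+1})\ll b(y_n)$, the filter is completely prime. By sobriety it is the filter of open neighborhoods of a unique point $q(y)$. All points lying over $y_n$ are mapped into $b(y_n)$, so $q$ is continuous.
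\end{proof}

\begin{Lem}
\label{lem:dominate}
Let $u\ll a$. There are a metrizable profinite set $P(u,a)$ and a continuous map $q:P(u,a)\to a$ with the following property. For every profinite $C$ and every continuous $\gamma:C\to u$, there is a continuous $\lambda:C\to P(u,a)$ with $q\lambda\le\gamma$.
\end{Lem}

\begin{proof}
We may assume $u\neq\varnothing$. We build a tower as in Lemma~\ref{lem:tower}, with additional labels $u(v)\ll b(v)$. Let $V_0$ be one point, labelled by $u\ll a$. Given $v\in V_{n-1}$, cover $u(v)$ by finitely many non-empty open sets $u(v')$ for which there is a $b(v')$ with $u(v')\ll b(v')\prec_nb(v)$. These $v'$ form the fiber of $V_n$ over~$v$. Let $P(u,a)=\lim V_n$.

Every open cover of a profinite set is refined by a finite clopen partition. So we can choose inductively compatible locally constant maps $\lambda_n:C\to V_n$ with $\gamma(c)\in u(\lambda_nc)$. Let $\lambda$ be their limit. Every neighborhood of $q\lambda(c)$ contains some $b(\lambda_nc)$, hence contains~$\gamma(c)$.
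\end{proof}

\begin{Prop}
\label{prop:noncompact}
Let $K$ be a metrizable profinite set with a continuous map to~$X$. Then $X$ is presented by a graph with vertices $\coprod_{n\in\bbN}P_n$ and edges $\coprod_{n\in\bbN}F_n$, such that all $P_n$ and $F_n$ are profinite, both ends of every edge in $F_n$ lie in $P_n\sqcup P_{n+1}$, and $K$ is a clopen subspace of $P_0$ over~$X$.
\end{Prop}

\begin{proof}
Let $P$ be a metrizable profinite set with a continuous map $q:P\to X$. We define a larger one, $P^+$, as follows. Write $P=\lim V_n$, where the $V_n$ are finer and finer finite clopen partitions. For $D\in V_n$, let $O_D$ be the intersection of those $U_j$ with $j\le n$ that contain $q(D)$. As $q(D)$ is compact, there are basic open sets with $q(D)\subseteq u\ll a\subseteq O_D$. Put a copy of $P(u,a)$ in position~$D$, and let $P^+$ be the result of Remark~\ref{rem:accum}.

The map $q:P^+\to X$ is continuous at each $y\in P$. Indeed, if $q(y)\in U_j$, choose $m\ge j$ such that $q$ maps the block $y_m$ into~$U_j$; then $q(N_m(y))\subseteq U_j$. By construction:
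\begin{equation}
\label{eq:plus}
\begin{array}{c}
\textrm{every neighborhood of $y\in P$ in $P^+$ contains}\\
\textrm{one of the copies of some $P(u,a)$ with $q(y)\in u$.}
\end{array}
\end{equation}

Let $\mathcal K$ be the countable family obtained by iterating $P\mapsto P^+$, starting from $K$ and from the $P(u,a)$ for basic $u\ll a$. Take the vertices $\coprod_{P\in\mathcal K}P$. Join each point of $P$ to its image in~$P^+$. Join each point of a copy of $P(u,a)$ in $P^+$ to the corresponding point of $P(u,a)$. Finally, for all basic $u\ll a$, all $P\in\mathcal K$ and all clopen $C\subseteq P$ with $q(C)\subseteq u$, attach an arrow from a map $\lambda:C\to P(u,a)$ given by Lemma~\ref{lem:dominate} to the inclusion $C\to P$. We get a graph $H$ over $X$, whose vertices and edges are countable disjoint unions of profinite sets.

We claim that $H$ presents~$X$. Let $O,O'$ be open in $X$ and let $x\in O\smallsetminus O'$. Choose basic open sets with $x\in u\ll a\subseteq O$. Some $y\in P(u,a)$ has $q(y)\le x$, and then $q(y)\in O\smallsetminus O'$. So $q^{-1}$ is injective. Now let $W\in\calO(H)$, and let $O$ be the union of the $u$ such that $P(u,a)\subseteq W$ for some~$a$. Let $y\in P\in\mathcal K$. If $q(y)\in O$, then $y\in W$ because of the arrows. If $y\in W$, then $q(y)\in O$ by~\eqref{eq:plus}. By Remark~\ref{rem:arrow}, it follows that $W=q^{-1}O$.

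Exhaust $H$ by compact open subgraphs $H_0\subseteq H_1\subseteq\cdots$ with $K\subseteq V(H_0)$. Put $P_n=V(H_n)$ and $F_n=E(H_n)\sqcup V(H_n)$, where the second summand joins each point of $P_n$ to its copy in $P_{n+1}$. This telescope has the same invariant open sets as~$H$.
\end{proof}

\begin{center}
*\ *\ *
\end{center}

From now on, $X$ moreover has connected limits. In particular it is compact.

\begin{Def}
A \emph{labelled graph} is a discrete graph $G$ with an open set $b(c)\subseteq X$ for each vertex or edge $c$, such that $b(e)\subseteq b(se)\cap b(te)$ for all edges~$e$. For $Z\subseteq X$, let $G_Z$ be the subgraph of those $c$ whose label meets~$Z$. We call $G$ \emph{good} if $G_x$ is non-empty and connected for every point $x\in X$. Paths may use edges in either direction.
\end{Def}

If $G$ is good and $Z$ is connected, then $G_Z$ is connected. Indeed, $G_Z$ is the union of the $G_z$ for $z\in Z$, and the component of $G_Z$ containing $G_z$ is a locally constant function of~$z$. The next lemma is where connectedness of limits is used.

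\begin{Lem}[Shrinking Lemma]
\label{lem:shrink}
Every good labelled graph $G$ has a finite subgraph which is good for some smaller, non-empty labels.
\end{Lem}

\begin{proof}
Choose vertices $v_1,\ldots,v_r$ and open sets $u_j\ll b(v_j)$ which cover~$X$. Fix $j$ and~$k$. For a finite subgraph $\Gamma$ containing $v_j$ and $v_k$, let
\[
D_\Gamma=\{\,x\in u_j\cap u_k\mid v_j\textrm{ and }v_k\textrm{ are not connected in }\Gamma_x\,\}.
\]
These sets decrease as $\Gamma$ grows. We claim that one of them is empty. If not, they all belong to some ultrafilter~$\calU$. Let $Z$ be its set of limits. A compact set between $u_j$ and $b(v_j)$ belongs to $\calU$, hence meets~$Z$. So $v_j\in G_Z$, and likewise $v_k\in G_Z$. Since $Z$ is connected, there is a path $\Gamma$ from $v_j$ to $v_k$ in~$G_Z$. The finitely many labels along $\Gamma$ are open sets meeting $Z$, so they belong to~$\calU$. Some point of $D_\Gamma$ therefore lies in all of them, which is absurd.

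Hence there is a finite subgraph $\Gamma$ such that, for every $x$, all the $v_j$ with $x\in u_j$ lie in a single component $\Gamma'_x$ of~$\Gamma_x$. Set $b'(c)=\{x\mid c\in\Gamma'_x\}$. This set is open, since both the condition $x\in u_j$ and a path from $v_j$ to $c$ in $\Gamma_x$ persist near~$x$. With these labels $\Gamma$ is good. Discard the vertices and edges whose label is empty.
\end{proof}

\begin{Lem}
\label{lem:nerves}
There are finite good labelled graphs $G_n$ with non-empty labels, and graph morphisms $G_0\xleftarrow{\pi}G_1\xleftarrow{\pi}\cdots$, such that:
\begin{enumerate}[\rm(i)]
\item Every vertex $v$ has a loop $\ell_v$ with label $b(v)$.
\item For every vertex $v$ of $G_n$, $n\ge1$, we have $b(v)\prec_nb(\pi v)$.
\item For every edge $e$ of $G_n$, $n\ge1$, we have $b(se)\cup b(te)\subseteq b(\pi e)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $G_0$ be one vertex and one loop, both labelled by~$X$. Given $G_{n-1}$, define a labelled graph $G$ mapping to it. For each edge $e$ of $G_{n-1}$ and each $u\prec_nb(e)$, take a new edge with two new end points, lying over $e$, $se$ and $te$, and label all three by~$u$. For any two new vertices $w,w'$ over the same vertex $v$, add an edge from $w$ to $w'$, lying over $\ell_v$ and labelled by $b(w)\cap b(w')$.

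For each $x$, the map $G_x\to(G_{n-1})_x$ is surjective on edges and on vertices, and any two vertices in the same fiber are adjacent. So $G$ is good. It satisfies (ii) and~(iii), and these conditions survive shrinking. Apply Lemma~\ref{lem:shrink}, and add at each remaining vertex $w$ a loop $\ell_w$ over $\ell_{\pi w}$ with the same label as~$w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:present}]
The empty graph presents the empty space, so we keep the above hypotheses. Let $K=\lim V(G_n)$ and $E_\infty=\lim E(G_n)$, and let $q:K\to X$ be given by Lemma~\ref{lem:tower}. For $e\in E_\infty$, condition~(iii) gives $b(se_{n+1})\subseteq b(e_n)\subseteq b(te_n)$, and the same with $s$ and $t$ exchanged. So $q(se)=q(te)$.

Take the presentation of Proposition~\ref{prop:noncompact} for this~$K$. We are going to make $P_n$ and $F_n$ accumulate to $K$ and~$E_\infty$. The vertex labels of $G_n$ cover $X$, so we can choose a locally constant position $P_n\to V(G_n)$ such that
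\begin{equation}
\label{eq:position}
q(y)\textrm{ belongs to the label of the position of }y,\textrm{ for all }y\in P_n.
\end{equation}

Both ends of an edge $e\in F_n$ now have a position in $V(G_n)$; for an end in $P_{n+1}$ we apply~$\pi$. These positions lie in $(G_n)_{q(e)}$, so they are joined by a path of positive length in that graph. The same path works for all edges near~$e$. Partition $F_n$ into finitely many clopen sets $C$, on each of which a single path works. If the path for $C$ has length $l$, subdivide every edge in $C$ into $l$ edges. That is, replace $C$ by $l$ copies of $C$ in $F_n$, and add $l-1$ copies of $C$ to $P_n$, mapped to $X$ by $e\mapsto q(e)$. Position and orient these copies as the successive edges and vertices of the path.

Subdivision does not change the invariant open sets, and \eqref{eq:position} still holds. In addition we now have locally constant positions $F_n\to E(G_n)$ which are compatible with $s$ and~$t$. Remark~\ref{rem:accum} gives profinite sets
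\[
V=K\cup\coprod_nP_n\qquad\textrm{and}\qquad E=E_\infty\cup\coprod_nF_n\,.
\]
The maps $s,t:E\to V$ are continuous, since they send $N_m(e)$ into $N_m(se)$ and $N_m(te)$ respectively. The map $q:V\to X$ is continuous, since $q(N_m(y))\subseteq b(y_m)$ by~\eqref{eq:position}. Finally, add to $E$ one more copy of $K$, joining each point of $K\subseteq V$ to its copy in~$P_0$.

We have obtained a profinite graph over~$X$. An invariant open set $W$ agrees on $\coprod_nP_n$ with $q^{-1}O$ for a unique open $O\subseteq X$. The edges added last force the two sets to agree on $K$ as well. So this graph presents~$X$.
\end{proof}

\section{From profinite graphs to smashing frames}
\label{se:glue}

\begin{Thm}
\label{thm:glue}
For every profinite graph $H$ there is a rigidly-compactly generated tensor-triangulated category $\cat T$ with $\Sm(\cat T)\cong\calO(H)$. If $\calO(H)$ has exactly two complemented elements, then $\Spc(\cat T^c)$ is a point.
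\end{Thm}

\begin{Rem}
\label{rem:input}
Here is the input from Appendix~\ref{app:path}. We have a semisimple $\bbQ$-linear tensor category $\cat V$ with a rigid object $Q$, two commutative algebras $A$ and $B$ in $\cat V$, and two algebra morphisms $A\rightrightarrows B$. They give rigidly-compactly generated derived $\infty$-categories of modules, and base-change functors
\[
\Phi_0,\Phi_1:\ \cat P=\Der(A)\longrightarrow\cat C=\Der(B).
\]
There is an $A$-linear map $\nu:A\otimes Q\to A$ such that $\Phi_0(\nu)=0$, whereas $\Phi_1(\nu):B\otimes Q\to B$ is a split epimorphism. The key fact, Theorem~\ref{thm:simple}, is that each of $\cat P$ and $\cat C$ has exactly two smashing $\otimes$-ideals.

We think of $\cat P$ as a path with two ends in~$\cat C$. A morphism can change from zero to split along this path, but an idempotent cannot change at all.
\end{Rem}

\begin{Rem}
\label{rem:stalks}
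For a profinite set $Y$, let $\bbQ^Y$ denote the ring of locally constant rational functions. Put $\cat P(Y)=\Der(A\otimes\bbQ^Y)$ and $\cat C(Y)=\Der(B\otimes\bbQ^Y)$. Evaluation at $y\in Y$ gives a stalk functor $M\mapsto M_y$ to $\cat P$, respectively to $\cat C$, which is monoidal and preserves colimits. For a compact object $x$ of $\cat P$, respectively of $\cat C$, the group $\Hom(x,M)$ is a $\bbQ^Y$-module whose localization at $y$ is $\Hom(x,M_y)$. Hence the stalks are jointly conservative. Also, a morphism $\unit\to M$ which vanishes at $y$ vanishes at all points near~$y$.
\end{Rem}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
We first make the graph bipartite. Let $Y_0=E(H)$, $Y_1=V(H)$ and $Z=E(H)\sqcup E(H)$. Let $r_0:Z\to Y_0$ be the fold map and let $r_1=(s,t):Z\to Y_1$. Then $\calO(H)$ is the frame of pairs of open sets $a_i\subseteq Y_i$ such that $r_0^{-1}a_0=r_1^{-1}a_1$. We view such a pair as the open subset $a_0\sqcup r_0^{-1}a_0\sqcup a_1$ of $Y_0\sqcup Z\sqcup Y_1$.

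\smallbreak
\emph{The category.} Let $\cat D$ be the limit of the following diagram of presentably symmetric monoidal stable $\infty$-categories (see~\cite{Lurie} for this language):
\[
\cat C(Y_0)\xrightarrow{\ r_0^*\ }\cat C(Z)\xleftarrow{\ \Phi_0\ }\cat P(Z)\xrightarrow{\ \Phi_1\ }\cat C(Z)\xleftarrow{\ r_1^*\ }\cat C(Y_1)\,.
\]
An object consists of $M_i\in\cat C(Y_i)$, $M\in\cat P(Z)$ and isomorphisms $\alpha_i:\Phi_iM\to r_i^*M_i$ for $i=0,1$. Colimits and tensor products are computed componentwise, and an object is rigid if its components are. Mapping spectra in $\cat D$ are finite limits of mapping spectra of the components. So the unit of $\cat D$ is compact, and hence so is every rigid object.

Let $\cat T$ be the homotopy category of the localizing subcategory of $\cat D$ generated by the rigid objects. It is rigidly-compactly generated. It has jointly conservative stalk functors at the points $z\in Y_0\sqcup Z\sqcup Y_1$, with values in $\cat C$ or~$\cat P$.

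\smallbreak
\emph{The map.} For $\cat S\in\Sm(\cat T)$, every stalk of the idempotent triangle of $\cat S$ is an idempotent triangle in $\cat C$ or~$\cat P$. By Remark~\ref{rem:input}, one of $(\be_{\cat S})_z$ and $(\bff_{\cat S})_z$ is zero and the other one is the unit. Define
\[
a(\cat S)=\{z\mid(\bff_{\cat S})_z=0\}=\{z\mid\textrm{the stalk functor at $z$ does not annihilate }\cat S\}.
\]
A right-idempotent $\bff$ is zero if and only if $\unit\to\bff$ is zero. So $a(\cat S)$ is open by Remark~\ref{rem:stalks}. For $z\in Z$ we have $(\bff_{\cat S})_{r_iz}\simeq\Phi_i((\bff_{\cat S})_z)$, so $z\in a(\cat S)$ if and only if $r_iz\in a(\cat S)$. Thus $a(\cat S)\in\calO(H)$.

Testing the condition $\be_{\cat S}\otimes\bff_{\cat S'}=0$ on stalks shows that $\cat S\subseteq\cat S'$ if and only if $a(\cat S)\subseteq a(\cat S')$. The second description of $a(\cat S)$ shows that $a(-)$ turns joins into unions. It remains to prove that $a(-)$ is surjective.

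\smallbreak
\emph{Surjectivity.} Let $(a_0,a_1)\in\calO(H)$ and choose a point of $a_0\sqcup a_1$. Every compact subset of $a_i$ lies in a clopen subset of $Y_i$ contained in~$a_i$. So we can choose inductively clopen sets $C_i^0\subseteq C_i^1\subseteq\cdots\subseteq a_i$, with the chosen point in $C^0_0\sqcup C^0_1$, such that
\begin{equation}
\label{eq:interleave}
r_0^{-1}C_0^n\ \subseteq\ r_1^{-1}C_1^n\ \subseteq\ r_0^{-1}C_0^{n+1}\qquad\textrm{for all }n.
\end{equation}
The unions $\bigcup_nC_i^n$ define an element $c\in\calO(H)$, and $(a_0,a_1)$ is a union of such elements. So it suffices to find $\cat S$ with $a(\cat S)=c$.

Let $\tilde Q=Q\oplus\unit$, with projection $p:\tilde Q\to\unit$ and inclusion $j:\unit\to\tilde Q$. Since $\Phi_1(\nu)$ splits, $B\otimes\tilde Q$ is the direct sum of $\Ker\Phi_1(\nu)$ and two copies of~$B$. Exchanging these copies gives an automorphism $\sigma$ of $B\otimes\tilde Q$ such that
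\[
p\,\sigma=\Phi_1(\nu,0).
\]
For each $n$, partition $Z$ into the three clopen sets
\[
Z_n^{\rm on}=r_0^{-1}C_0^n\,,\qquad Z_n^{\rm mid}=r_1^{-1}C_1^n\smallsetminus Z_n^{\rm on}\,,\qquad Z_n^{\rm off}=Z\smallsetminus r_1^{-1}C_1^n\,.
\]

We define a rigid object $x_n$ and a morphism $g_n:x_n\to\unit$. Each of the three components of $x_n$ is the free module on~$\tilde Q$. Over $Y_i$, the morphism $g_n$ is $p$ on $C_i^n$ and zero elsewhere. Over $Z$, the gluing isomorphisms and $g_n$ are given in the first three columns below.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc|cc}
&\ \alpha_0\ &\ \alpha_1\ &\ g_n\textrm{ at }z\ &\ g_n\textrm{ at }r_0z\ &\ g_n\textrm{ at }r_1z\ \\ \hline
z\in Z_n^{\rm on}&\id&\id&p&p&p\\
z\in Z_n^{\rm mid}&\id&\sigma&(\nu,0)&0&p\\
z\in Z_n^{\rm off}&\id&\id&0&0&0
\end{array}
\]
The last two columns show that $\Phi_i(g_n)=r_i^*(g_n)\,\alpha_i$ in each row, as required.

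Next, define $\tau_n:x_n\to x_{n+1}$ to be $j\,g_n$ in each component. This is compatible with the gluing isomorphisms. Indeed, over $Z_n^{\rm off}$ all the maps involved are zero. The rest of $Z$ lies in $Z_{n+1}^{\rm on}$ by~\eqref{eq:interleave}, where the gluing isomorphisms of $x_{n+1}$ are identities. We also have $g_{n+1}\tau_n=g_n$, because $g_{n+1}=p$ wherever $g_n\neq0$.

All components are free modules in degree zero, and mapping spaces between those are discrete. So no higher coherences have to be checked, and we have defined a diagram $x_0\to x_1\to\cdots\to\unit$ in~$\cat D$. Let $\be=\colim x_n$, which belongs to $\cat T$, and let $\bff$ be the cone of $\be\to\unit$.

If $z\notin c$, all the $\tau_n$ vanish at $z$, so $\be_z=0$. If $z\in c$, then $\tau_n=jp$ and $g_n=p$ at $z$ for all large~$n$. So $\be_z\to\unit$ is an isomorphism and $\bff_z=0$. Therefore $\be\otimes\bff=0$, and the smashing $\otimes$-ideal $\cat S=\Ker(\bff\otimes-)$ satisfies $a(\cat S)=c$.

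\smallbreak
\emph{The Balmer spectrum.} Let $0\neq x\in\cat T^c$. The localizing $\otimes$-ideal $\cat S$ generated by $x$ is smashing~\cite[\S\,4]{BF}, and $a(\cat S)=\{z\mid x_z\neq0\}$. This set is also closed, by Remark~\ref{rem:stalks} applied to the coevaluation $\unit\to x\otimes x^\vee$. So $a(\cat S)$ is non-empty and complemented in~$\calO(H)$. Under the hypothesis of the last statement, we get $\cat S=\cat T$. Hence $x$ generates $\cat T^c$ as a thick $\otimes$-ideal, and $0$ is the only prime.
\end{proof}

\section{Classification of the countably based smashing frames}
\label{se:class}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be a smashing frame with a countable basis. By Corollary~\ref{cor:cont} and Remark~\ref{rem:frames}, $L\cong\calO(X)$ with $X$ locally compact and sober. By Proposition~\ref{prop:conn}, $X$ has connected limits. Conversely, if $L\cong\calO(X)$ for such an $X$ and $L$ has a countable basis, then $X$ is second countable. Theorems~\ref{thm:present} and~\ref{thm:glue} show that $L$ is a smashing frame.
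\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real-intro}]
In both cases there are a compact Hausdorff space $Y$ and a closed reflexive relation $R\subseteq Y\times Y$ such that $\calO(X)$ is the frame of open sets $O\subseteq Y$ satisfying
\[
y\in O\ \textrm{ and }\ (y,y')\in R\quad\Longrightarrow\quad y'\in O.
\]
For $X$ stably compact, take the patch topology and the order~$\le$; see~\cite[\S\,VI-6]{GHKLMS}. For a coequalizer of $s,t:E\to Y$, take the union of the diagonal and of the images of $(s,t)$ and $(t,s)$.

Choose a continuous surjection $V\to Y$ with $V$ profinite, and let $C\subseteq V\times V$ be the preimage of~$R$. Start from the graph with vertices $V$ and no edges, and attach an arrow from the first projection $C\to V$ to the second. Since $R$ is reflexive and $V\to Y$ is a quotient map, Remark~\ref{rem:arrow} shows that the resulting profinite graph $H$ has $\calO(H)\cong\calO(X)$. Now apply Theorem~\ref{thm:glue}.
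\end{proof}

The next example completes the proof of Theorem~\ref{thm:law-intro}.

\begin{Exa}
\label{exa:aleph1}
Let $K=I\cup\{\infty\}$ be the one-point compactification of a discrete set $I$ of cardinality~$\aleph_1$. Let $V$ be the one-point compactification of $K\times\bbN$, with new point~$\star$. Join $(\infty,n)$ to $(\infty,n+1)$ for all $n$, and $\star$ to itself. This is a profinite graph $H$ with edge space $\bar\bbN$, so $\calO(H)$ is a smashing frame. For $\iota\in I$, the invariant open sets
\[
a_{\iota,m}=(K\times\bbN)\smallsetminus\{(\iota,n)\mid n\ge m\}
\]
increase with $m$, and their union is $K\times\bbN$. Any function $\varphi:I\to\bbN$ takes some value $m$ infinitely often. The invariant open set $\bigwedge_\iota a_{\iota,\varphi(\iota)}$ then misses infinitely many points of $K\times\{m\}$. So it misses $(\infty,m)$, and hence $(\infty,0)$. Therefore
\[
\bigvee_\varphi\bigwedge_\iota a_{\iota,\varphi(\iota)}\ \neq\ K\times\bbN\ =\ \bigwedge_\iota\bigvee_m a_{\iota,m}\,.
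\]
Continuous lattices satisfy this distributive law for all index sets~\cite[\S\,I-2]{GHKLMS}. So this spatial smashing frame is not continuous, and the countable basis cannot be omitted from Theorem~\ref{thm:main}.
\end{Exa}

\begin{Exa}
Let $X$ be a convergent sequence whose limit point has been doubled. This space is second countable, compact, locally compact and sober. A non-principal ultrafilter has the two limit points as its set of limits, which is disconnected. So $\calO(X)$ is not a smashing frame.
\end{Exa}

This obstruction disappears if we only ask for an open part of a smashing frame.

\begin{Cor}
A frame $L$ with a countable basis is the frame of smashing $\otimes$-ideals contained in some smashing $\otimes$-ideal of some~$\cat T$ if and only if $L$ is continuous.
\end{Cor}

\begin{proof}
One direction is Corollary~\ref{cor:cont}. Conversely, write $L=\calO(X)$ with $X$ locally compact and sober. Add to $X$ a closed point whose only neighborhood is the whole space, keeping $X$ open. The new space is second countable, locally compact and sober. The new point is a limit of every ultrafilter and belongs to every non-empty closed set, so limits are connected. Apply Theorem~\ref{thm:main}.
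\end{proof}

\begin{Rem}
\label{rem:open}
We do not classify all smashing frames. Without a countable basis, Theorem~\ref{thm:law} and Proposition~\ref{prop:conn} give necessary conditions and Theorem~\ref{thm:glue} gives a sufficient one, and there is a gap between them. Our construction only produces spatial frames, so it does not reach the examples of~\cite{BH}. By Corollary~\ref{cor:cont}, those have no countable basis, even when $\cat T^c$ is countable. We also do not know whether every $\omega_1$-coherent continuous frame whose space has connected limits is a smashing frame.
\end{Rem}

\begin{Rem}
\label{rem:credits}
We close by separating what is borrowed from what is new. The description of smashing ideals by idempotent ideals of morphisms is due to Krause~\cite{Krause} and, with the tensor, to~\cite{BKS}. The law~\eqref{eq:law} is a countable, lattice-theoretic form of Grothendieck's axiom (AB6). Forms of that axiom, countable ones included, appear in Efimov's work on dualizable categories~\cite{Efimov}. Having connected limits is closely related to the strong compactness of Moerdijk and Vermeulen~\cite{MV}, although we use none of their results. Large smashing frames over a one-point Balmer spectrum already occur in~\cite{BH}.

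Our category $\cat P$ is modelled on the free construction with which Barthel, Hyslop and Ramzi~\cite{BHR} disproved the Nerves of Steel Conjecture; see also~\cite{Coulembier}. The infinite depth in Lemma~\ref{lem:depth} is the analogue of a familiar property of the equivariant polynomial ring studied by Sam and Snowden~\cite{SS}. As far as we know, the computation of $\Sm(\cat P)$, the gluing construction, the presentation by profinite graphs and the three theorems of the introduction are new.
\end{Rem}

\appendix
\section{A path with only two smashing ideals}
\label{app:path}

This appendix supplies the material quoted in Remark~\ref{rem:input}.

\begin{Rem}
For $\delta\in\bbQ$, Deligne's category $\Rep(\GL_\delta)$ is the universal idempotent-complete $\bbQ$-linear symmetric monoidal category with a rigid object $Q$ of dimension~$\delta$. Its objects are the summands of finite sums of mixed tensor powers of $Q$, and morphisms between such powers are spanned by the usual diagrams. In particular, $\End(\unit)=\bbQ$ and $\Hom(Q^{\otimes m},Q^{\otimes n})=0$ for $m\neq n$. If $\delta\notin\bbZ$, this category is abelian and semisimple. See~\cite[\S\,10]{Deligne}.

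Fix $\delta=1/2$ and let $\cat V=\Ind\Rep(\GL_\delta)$. Let $R$ be a commutative algebra in~$\cat V$. The modules $R\otimes x$ for $x\in\Rep(\GL_\delta)$ are rigid, finitely presented, projective generators of $\Mod(R)$. So the derived $\infty$-category $\Der(R)$, which is also the $\infty$-category of $R$-modules in $\Der(\cat V)$, is rigidly-compactly generated.
\end{Rem}

\begin{Def}
Let $\omega:\unit\to Q\otimes Q^\vee$ be the coevaluation. Put
\[
A=\Sym(Q)\qquad\textrm{and}\qquad B=\big(\Sym(Q)\otimes\Sym(Q^\vee)\big)/(\omega-1).
\]
Let $\gm\subset A$ be the augmentation ideal and let $\nu:A\otimes Q\to A$ be the multiplication. Let $\Phi_0$ be base change along $A\to A/\gm=\unit\to B$, and let $\Phi_1$ be base change along the obvious map $A\to B$. Then $\Phi_0(\nu)=0$, and the relation $\omega=1$ provides a section of~$\Phi_1(\nu)$.

An $A$-module is \emph{torsion} if it is the union of its submodules killed by the powers~$\gm^n$. Note that $\gm^n\neq0$, since $\Sym^nQ$ has dimension $\delta(\delta+1)\cdots(\delta+n-1)/n!$.
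\end{Def}

\begin{Lem}
\label{lem:B}
The category $\Der(B)$ is non-zero. If $M\otimes_BN=0$ in $\Der(B)$, then $M=0$ or $N=0$.
\end{Lem}

\begin{proof}
Let $\cat B\subseteq\Mod(B)$ consist of the summands of the $B\otimes x$ with $x\in\Rep(\GL_\delta)$. Let $\cat K$ be an idempotent-complete $\bbQ$-linear symmetric monoidal category. By extension of scalars, a linear tensor functor $\cat B\to\cat K$ amounts to a linear tensor functor $G:\Rep(\GL_\delta)\to\cat K$ together with an algebra morphism $G(B)\to\unit$ in $\Ind\cat K$. This is a rigid object $Q'$ of dimension $\delta$ with morphisms $\unit\to Q'\to\unit$ whose composite is the identity. Splitting off $\unit$, it is just a rigid object of dimension $\delta-1$.

Hence $\cat B\simeq\Rep(\GL_{\delta-1})$, and $\Mod(B)\simeq\Ind\cat B$ is semisimple with simple unit. Every object of $\Der(B)$ is thus a sum of shifts of simple objects. For $x$ simple, the unit is a summand of $x\otimes x^\vee$, so tensoring with $x$ kills no non-zero object.
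\end{proof}

\begin{Lem}
\label{lem:torsion}
If $M\in\Der(A)$ and $\Phi_1(M)=0$, then every $H^i(M)$ is torsion.
\end{Lem}

\begin{proof}
As an $A$-module, $B$ is the colimit of the free modules $A\otimes\Sym^n(Q^\vee)$ along multiplication by~$\omega$. So $B$ is flat over $A$, and $N=H^i(M)$ satisfies
\[
0=B\otimes_AN=\colim_n\,N\otimes\Sym^n(Q^\vee).
\]
Hence $N$ is the union of the kernels of the maps $\omega^n:N\to N\otimes\Sym^n(Q^\vee)$. This map is adjoint to the action $\Sym^nQ\otimes N\to N$, so its kernel is killed by~$\gm^n$.
\end{proof}

\begin{Lem}
\label{lem:depth}
If $M\in\Der(A)$ has torsion cohomology, then $\Hom(M,A)=0$.
\end{Lem}

\begin{proof}
Let $x\in\Rep(\GL_\delta)$, viewed as an $A$-module killed by~$\gm$. In characteristic zero, the Koszul complex $A\otimes\Lambda^\bullet Q\otimes x$ is a projective resolution of~$x$. So $\Ext^*_A(x,A)$ is the cohomology of $\Hom_{\cat V}(x,\Lambda^\bullet Q^\vee\otimes\Sym Q)$, where the differential $d$ is multiplication by~$\omega$. Let $h:\Lambda^iQ^\vee\otimes\Sym^jQ\to\Lambda^{i-1}Q^\vee\otimes\Sym^{j-1}Q$ be the contraction. We claim that
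\begin{equation}
\label{eq:homotopy}
dh+hd=(\delta+j-i)\cdot\id\qquad\textrm{on}\quad\Lambda^iQ^\vee\otimes\Sym^jQ.
\end{equation}
For a vector space of dimension $N$ with dual bases $X_k$ and $\xi_k$, we have $d=\sum_k\xi_kX_k$ and $h=\sum_k\partial_{\xi_k}\partial_{X_k}$. The commutation relations give $dh+hd=N+j-i$. In the basis of diagrams, both sides of~\eqref{eq:homotopy} have coefficients which are polynomial in~$\delta$. The diagrams are linearly independent on vector spaces of large dimension, so \eqref{eq:homotopy} follows.

The scalar $\delta+j-i$ is invertible, and $d$ preserves $j-i$. So the complex is contractible and $\Ext^*_A(x,A)=0$.

Let $\cat L$ be the localizing subcategory of $\Der(A)$ generated by these~$x$. We have shown that $\Hom(\cat L,A)=0$. A torsion module is the union of a sequence of submodules whose successive quotients are sums of such $x$, so it belongs to~$\cat L$. The truncation $\tau^{\ge0}M$ is the homotopy colimit of its bounded truncations, so it also belongs to~$\cat L$. Finally, every morphism $M\to A$ factors through $\tau^{\ge0}M$.
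\end{proof}

The last lemma uses translations in the affine space $\operatorname{Spec}(A)$.

\begin{Lem}
\label{lem:translate}
Let $\eta:A\to\bff$ be a non-zero right-idempotent in $\Der(A)$. Then $A\to H^0(\bff)$ is a monomorphism.
\end{Lem}

\begin{proof}
Let $\Delta:A\to A\otimes A$ be the comultiplication for which $Q$ is primitive. For a complex of $A$-modules $M$ and an $A$-module $N$, let $M*N$ be their tensor product in $\cat V$, on which $A$ acts through~$\Delta$. This is exact in both variables, so $-*N$ acts on $\Der(A)$.

If $\gm N=0$ then $\bff*N\simeq\bff\otimes_A(A\otimes N)$ is $\bff$-local. By induction, $\bff*(A/\gm^{n+1})$ is $\bff$-local for every~$n$. Hence the $A$-linear composite
\[
\theta:\ A\xrightarrow{\ \Delta\ }A*(A/\gm^{n+1})\xrightarrow{\ \eta*\id\ }\bff*(A/\gm^{n+1})
\]
factors through~$\eta$. So $H^0(\theta)$ vanishes on the kernel $I$ of $A\to H^0(\bff)$.

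Restrict $H^0(\theta)$ to $\Sym^nQ$ and project it, in $\cat V$, to the summand $H^0(\bff)\otimes\Sym^nQ$. The result is $\eta_0\otimes\id$, where $\eta_0:\unit\to H^0(\bff)$ is the morphism corresponding to~$\eta$. As $\bff\neq0$ we have $\eta_0\neq0$, so $\eta_0$ is a split monomorphism in~$\cat V$. Therefore $I\cap\Sym^nQ=0$ for all~$n$. Different symmetric powers of $Q$ have no simple summand in common, so $I=\bigoplus_n(I\cap\Sym^nQ)=0$.
\end{proof}

\begin{Thm}
\label{thm:simple}
Each of $\Der(A)$ and $\Der(B)$ has exactly two smashing $\otimes$-ideals.
\end{Thm}

\begin{proof}
Both categories are non-zero, and the case of $\Der(B)$ follows from Lemma~\ref{lem:B}. Let $\be\to A\to\bff\to\Sigma\be$ be an idempotent triangle in $\Der(A)$. By the same lemma, $\Phi_1(\be)=0$ or $\Phi_1(\bff)=0$.

In the first case, $\be\to A$ is zero by Lemmas~\ref{lem:torsion} and~\ref{lem:depth}. This morphism becomes an isomorphism after tensoring with $\be$, so $\be=0$. In the second case, $H^0(\bff)$ is torsion by Lemma~\ref{lem:torsion}. Since $A$ is finitely generated as a module, the map $A\to H^0(\bff)$ kills some $\gm^n\neq0$. So $\bff=0$ by Lemma~\ref{lem:translate}.
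\end{proof}

\end{document}
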